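\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\cR}{\mathcal R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}
\title[Higher Cocycle Superrigidity for Bernoulli Shifts]{Higher Cocycle Superrigidity for Bernoulli Shifts of Product Groups and of $\SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute higher cohomology groups of Bernoulli actions, a problem posed by Popa. Suppose that a countable group $\Gamma$ has a normal subgroup which is a product of $m$ nonamenable groups. We show that in every degree $k<m$ the measurable cohomology of a Bernoulli shift of $\Gamma$, with coefficients in the circle or in any other abelian Lie group, equals the cohomology of $\Gamma$. The bound on $k$ is sharp. The same conclusion holds for $\SL_n(\Z)$ when $n\geq 3k+2$. In particular, for $n\geq 8$ the Bernoulli equivalence relation of $\SL_n(\Z)$ has second cohomology $\Z/2\Z$, and it underlies exactly two Cartan inclusions. The proof resembles in outline the homoclinic method, used by Schmidt and by Chung and Jiang for continuous $1$-cocycles, but applies to measurable cocycles of any degree.
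\end{abstract}
\maketitle

\section{Introduction}

Feldman and Moore \cite{FM} attached cohomology groups $H^k(\cR,A)$ to every countable measured equivalence relation $\cR$. If $\cR$ is the orbit relation of a free probability measure preserving (p.m.p.) action $\Gamma\curvearrowright(X,\mu)$, these are the groups $H^k(\Gamma,L^0(X,A))$, where $L^0(X,A)$ is the module of measurable $A$-valued functions modulo null sets. They are invariants of orbit equivalence, and $H^2(\cR,\T)$ classifies the Cartan inclusions of von Neumann algebras that give rise to $\cR$. The constant functions induce a homomorphism
$$\iota_k:H^k(\Gamma,A)\longrightarrow H^k(\Gamma,L^0(X,A)).$$
For a Bernoulli shift $X=(X_0,\mu_0)^\Gamma$, degree one is governed by the following result, whose scalar case for Kazhdan groups is due to Popa and Sasyk \cite{PS}.

\medskip
\textbf{Popa's cocycle superrigidity theorem} \cite{Popa07,Popa08}: Suppose that $\Gamma$ has an infinite normal subgroup which either has relative property (T), or is the product of a nonamenable group and an infinite group. Then every measurable $1$-cocycle of a Bernoulli shift of $\Gamma$, with values in a countable group or a compact metrizable group, is cohomologous to a homomorphism.
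\medskip

Popa \cite[Section 6]{Popa07} raised the problem of calculating the higher groups for Bernoulli actions, above all $H^2(\cR,\T)$, and asked whether they too reduce to the cohomology of $\Gamma$. The groups of degree at least two vanish for hyperfinite relations \cite{FM}, and more generally for treeable ones (see \cite{Kida} for degree two). Apart from such vanishing for dimension reasons, we know of no earlier calculation in any degree $k\geq2$. The closest result is negative: Jiang \cite{Jiang} found Kazhdan groups for which $\iota_2$ is not onto. So the hypotheses that work in degree one do not suffice in degree two.

What replaces them has a parallel in topological dynamics. Schmidt \cite{Schmidt} untwisted continuous $1$-cocycles on full shifts over $\Z^d$, $d\geq 2$, by means of the homoclinic relation. Chung and Jiang \cite{CJ} showed that the relevant property of the acting group is to have one end, and Cohen \cite{Cohen} removed their assumption that the group is not torsion. Having one end means that finitely supported $1$-cocycles have finitely supported primitives. A product of $m$ infinite groups of finite type has the analogous property in all degrees below $m$. Our first theorem shows that the measurable theory follows this pattern once the factors are nonamenable.

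Throughout, $A$ is a second countable abelian Lie group, for instance $\T$, $\R$ or a countable discrete abelian group. The base of a Bernoulli shift is any nontrivial standard probability space.

\begin{thm}\label{T-product}
Let $\Gamma$ be a countable group with a normal subgroup of the form $\Gamma_1\times\cdots\times\Gamma_m$, where every $\Gamma_i$ is nonamenable. Then for every Bernoulli shift of $\Gamma$, every $A$ and every $k<m$, the map $\iota_k$ is an isomorphism.
\end{thm}

No finiteness assumption is placed on the factors. The theorem also gives information about groups that merely contain many products.

\begin{thm}\label{T-SL}
Let $\Gamma$ be a subgroup of finite index in $\SL_n(\Z)$. Then for every Bernoulli shift of $\Gamma$ and every $A$, the map $\iota_k$ is an isomorphism whenever $n\geq 3k+2$.
\end{thm}

The range in Theorem \ref{T-product} cannot be enlarged. We write $\F_r$ for the free group of rank $r$.

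\begin{thm}\label{T-sharp}
If $r>m\geq1$, then $(\F_r)^m$ has a Bernoulli shift for which $\iota_m$ is not onto, with $A=\Z/2\Z$.
\end{thm}

These results have the following consequences for equivalence relations.

\begin{cor}\label{C-main}
\begin{enumerate}
\item If $\cR$ is the orbit relation of a Bernoulli shift of $\SL_n(\Z)$ with $n\geq8$, then $H^2(\cR,\T)\cong\Z/2\Z$. Up to isomorphism, exactly two Cartan inclusions have equivalence relation $\cR$.
\item For every sequence $(K_k)_{k\geq1}$ of compact metrizable abelian groups there is an ergodic equivalence relation $\cR$ of type $\mathrm{II}_1$ such that $H^k(\cR,\T)\cong K_k$ for all $k\geq1$.
\end{enumerate}
\end{cor}

This settles the calculation problem in every degree. We do not characterize the groups for which $\iota_k$ is an isomorphism, and we do not claim that the bound in Theorem \ref{T-SL} is optimal.

Let us explain the proof of Theorem \ref{T-product}. The argument of \cite{CJ} compares a cocycle $c$ at two points $x,x'$ that differ in finitely many coordinates. The discrepancy between $c(\cdot,x)$ and $c(\cdot,x')$ has finite support in the Cayley graph, and one-endedness makes it a coboundary. Its primitive is a function of $(x,x')$, from which the transfer map is recovered. Our proof resembles this scheme, with small measure in place of finite support.

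The first step, which is the main one, shows that a cocycle of degree $k<m$ that is close to zero is a coboundary modulo constants. We use one factor $\Gamma_i$ to move the cocycle $u$ to a translate $hu$. The cocycle identity gives $hu-u=\delta v$ along the other factors, and induction bounds $v$ independently of $h$. Nonamenability lets us choose $h$ so that $hu$ is negligible near the set where $u$ is large. Cutting $v$ off near that set yields a primitive for the large part of $u$. What remains takes values in the Lie algebra of $A$ and is removed by averaging.

In the second step we join two independent configurations $x,x'$ by a continuous path, using Popa's malleable deformation \cite{Popa07}. By the first step the cohomology class is constant along the path, so $c(\cdot,x')-c(\cdot,x)$ is a coboundary modulo constants.

The third step passes from two variables back to one. In degree one this is the untwisting lemma of Popa and Furman \cite{Popa07,Furman}. In higher degrees we use a resolution by functions of several independent configurations, as in Moore's measurable cohomology \cite{Moore}.

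The inequality of the first step is a measurable form of small set coboundary expansion. For finite complexes, such inequalities were proved by local methods in \cite{KKL,EK}, and in \cite{DLV} for cubical complexes. Gohla and Thom \cite{GT} applied expansion to cohomology with coefficients in measure algebras. Vanishing below the number of factors, and its transfer to arithmetic groups through actions on complexes, have precedents in bounded, $\ell^2$- and unitary cohomology \cite{Monod,BFS,BS}.

Section 2 sets up the cochain complexes and their norms. Section 3 contains the first step. In Section 4 we carry out the other two steps and prove Theorems \ref{T-product} and \ref{T-SL}. Theorem \ref{T-sharp} is proved in Section 5 and Corollary \ref{C-main} in Section 6.

\section{Measurable cohomology, products of free groups, and norms on cochains}

\subsection{Measurable cohomology}
We write $A$ additively. For a p.m.p.\ action of a countable group $\Gamma$ on a standard probability space $(X,\mu)$, put
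$$M(X)=L^0(X,A),\qquad W(X)=M(X)/A,$$
where $A$ is embedded as the constants and $(gf)(x)=f(g^{-1}x)$. The long exact sequence of $0\to A\to M(X)\to W(X)\to0$ shows that
\begin{equation}\label{E-reduction}
H^{k-1}(\Gamma,W(X))=H^k(\Gamma,W(X))=0\ \Longrightarrow\ \iota_k\text{ is an isomorphism}.
\end{equation}
Our task is therefore to prove vanishing for $W(X)$. Cohomology in negative degrees is zero, and \cite{Brown} is our reference for homological algebra.

\begin{lem}\label{L-algebra}
Let $V$ be a $G$-module and let $k\geq0$.
\begin{enumerate}
\item If $N$ is normal in $G$ and $H^q(N,V)=0$ for all $q<k$, then $H^q(G,V)=0$ for all $q<k$, and the restriction $H^k(G,V)\to H^k(N,V)$ is injective.
\item If $0\to V\to V_0\to V_1\to\cdots$ is an exact sequence of $G$-modules and $H^{k-p}(G,V_p)=0$ for all $p\geq1$, then $H^k(G,V)\to H^k(G,V_0)$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
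Part (1) follows from the Hochschild--Serre spectral sequence. For (2), let $Z_p$ be the kernel of $V_p\to V_{p+1}$, so that $Z_0=V$. The sequence
$$H^{k-p-1}(G,Z_{p+1})\to H^{k-p}(G,Z_p)\to H^{k-p}(G,V_p)$$
is exact. Descending induction from $p=k+1$ gives $H^{k-p}(G,Z_p)=0$ for $p\geq1$. The case $p=0$ is then the assertion.
\end{proof}

Let $X$ and $Y$ be p.m.p.\ $\Gamma$-spaces. Define $d:M(X\times Y^p)\to M(X\times Y^{p+1})$, for $p\geq0$, by
$$df(x,y_0,\dots,y_p)=\sum_{i=0}^p(-1)^if(x,y_0,\dots,\widehat{y_i},\dots,y_p).$$
This map is equivariant, preserves constants and satisfies $d^2=0$.

\begin{lem}\label{L-Fubini}
The sequence
$$0\to W(X)\xrightarrow{d}W(X\times Y)\xrightarrow{d}W(X\times Y^2)\xrightarrow{d}\cdots$$
is exact. In particular, taking $X$ to be a point, so is
$$0\to W(Y)\xrightarrow{d}W(Y^2)\xrightarrow{d}W(Y^3)\xrightarrow{d}\cdots.$$
\end{lem}

\begin{proof}
Consider first the sequence with $M$ in place of $W$. Its first map is injective. Suppose that $p\geq1$ and that $f\in M(X\times Y^p)$ satisfies $df=0$. By Fubini's theorem we can fix a value $y$ of the variable $y_0$ for which this identity holds almost everywhere in the other variables. It then reads $f=dg$, where $g(x,\cdot)=f(x,y,\cdot)$. Hence this sequence is exact. The constants form the exact subcomplex $0\to A\xrightarrow{1}A\xrightarrow{0}A\xrightarrow{1}\cdots$, so the quotient is exact as well.
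\end{proof}

\begin{definition}
A p.m.p.\ action of $H$ on $X$ has \emph{spectral gap} if for every $\lambda>0$ there is a finitely supported probability measure $\nu$ on $H$ such that $\nu*f=\sum_h\nu(h)\,hf$ satisfies
$$\Big\|\nu*f-\int f\,d\mu\Big\|_2\leq\lambda\|f\|_2\qquad\text{for all }f\in L^2(X).$$
\end{definition}

\begin{example}\label{Ex-gap}
Let $X$ be a Bernoulli shift of $\Gamma$, and let $H$ act on $X$ through a homomorphism $H\to\Gamma$ with nonamenable image. This action has spectral gap. Indeed, the mean zero part of $L^2(X)$ embeds in a multiple of the regular representation of $\Gamma$. By Kesten's theorem \cite{Kesten}, some finitely supported probability measure on $H$ acts on it with norm less than one. Take its convolution powers.
\end{example}

\subsection{Products of free groups}\label{S-complex}
Let $F_i$ be free on a finite set $S_i$, for $1\leq i\leq m$, and let $V$ be a module over $F=F_1\times\cdots\times F_m$. We define complexes $C_j(V)$ for $0\leq j\leq m$. The complex $C_0(V)$ is $V$, placed in degree zero. For $j\geq1$, set
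\begin{gather*}
C_j^k(V)=C_{j-1}^k(V)\oplus C_{j-1}^{k-1}(V)^{S_j},\\
\delta(u,v)=\big(\delta u,\ (su-u-\delta v_s)_{s\in S_j}\big).
\end{gather*}
Up to signs, this is the complex obtained from the tensor product of the resolutions $0\to(\Z F_i)^{S_i}\to\Z F_i\to\Z\to0$. So $C_m(V)$ computes $H^*(F,V)$.

Each $C_j^k(V)$ is a finite power of $V$, and it is zero unless $0\leq k\leq j$. The differential of $C_j(V)$ is a matrix with entries $0$ or $\pm(s-1)$, where $s\in S_1\cup\cdots\cup S_j$. The factors $F_i$ with $i>j$ act coordinatewise on $C_j(V)$ and commute with $\delta$.

\subsection{Norms on cochains}
Let $E$ be the Lie algebra of $A$, which is zero if $A$ is discrete. The homomorphism $\exp:E\to A$ has discrete kernel and open image. Choose a Euclidean norm on $E$ in which all nonzero elements of the kernel have length at least $2$. Put
$$\|a\|=\min\big(1,\ \inf\{\|\xi\|:\exp\xi=a\}\big),$$
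with $\inf\varnothing=\infty$. Then $\|a-a'\|$ is a complete metric that induces the topology of $A$. We have $\|\exp\xi\|\leq\|\xi\|$, with equality if $\|\xi\|<1$. Every $a$ with $\|a\|<1$ has a unique \emph{lift} $\tilde a\in E$ with $\exp\tilde a=a$ and $\|\tilde a\|<1$.

For a finite tuple $u=(u_i)$ of measurable functions on $X$, with values in $A$ or in $E$, write
$$\|u\|(x)=\Big(\sum_i\|u_i(x)\|^2\Big)^{1/2},\qquad |u|=\Big(\int\|u\|^2\,d\mu\Big)^{1/2}.$$
Thus $\|u\|$ is a function and $|u|$ is a number. On powers of $M(X)$, the norm $|\cdot|$ is subadditive, complete and invariant, and it induces convergence in measure. The constants form a closed subgroup. So the quotient norm on powers of $W(X)$, also written $|\cdot|$, is complete.

Now let $F$ act on $X$ preserving $\mu$, and fix $j$. Let $D\geq1$ be at least twice the number of nonzero entries in each differential of $C_j$. For cochains with values in $A$ or in $E$ we have
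\begin{equation}\label{E-D}
|\delta v|\leq D|v|,\qquad \|\delta v\|_\infty\leq D\|v\|_\infty,
\end{equation}
where $\|v\|_\infty$ is the essential supremum of $\|v\|$. For $\Omega\subset X$, let $1_\Omega v$ equal $v$ on $\Omega$ and $0$ elsewhere. Let $\Omega_r$ be the union of the translates of $\Omega$ by the elements of word length at most $r$ in $F_1\times\cdots\times F_j$.

\begin{lem}\label{L-cut}
Let $v\in C_j^k(M(X))$, let $\Omega\subset X$ be measurable, and let $R\geq1$ be an integer. There is $r\in\{1,\dots,R\}$ such that
$$|\delta(1_{\Omega_r}v)-1_{\Omega_r}\delta v|\leq D\sqrt{2/R}\,|v|.$$
The same inequality holds with $X\setminus\Omega_r$ in place of $\Omega_r$.
\end{lem}

\begin{proof}
An entry $\pm(s-1)$ of $\delta$, acting on the coordinate $v_i$, contributes $\pm(1_{s\Omega_r}-1_{\Omega_r})\,sv_i$ to the difference. This term has the same norm as the restriction of $v_i$ to $\Omega_r\triangle s^{-1}\Omega_r$, a subset of $\Omega_{r+1}\setminus\Omega_{r-1}$. So the left side is at most $D|1_{\Omega_{r+1}\setminus\Omega_{r-1}}v|$. Each point lies in at most two of these shells, whence
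$$\sum_{r=1}^R|1_{\Omega_{r+1}\setminus\Omega_{r-1}}v|^2\leq2|v|^2.$$
Choose $r$ giving the smallest summand. Passing to the complement only changes the sign of the difference.
\end{proof}

\section{The filling property of small cochains}

In this section $F=F_1\times\cdots\times F_m$ is as in Section \ref{S-complex} and acts on $(X,\mu)$ preserving the measure. We abbreviate $M=M(X)$ and $W=W(X)$.

\begin{definition}
The complex $C_j(W)$ has the \emph{filling property in degree $k$} if there are $\varepsilon>0$ and $K\geq1$ such that, for each $u\in C_j^k(W)$ with $|u|\leq\varepsilon$, some $b\in C_j^{k-1}(W)$ satisfies
$$|b|\leq K|u|\qquad\text{and}\qquad|u-\delta b|\leq K|\delta u|.$$
\end{definition}

The property holds trivially for $k<0$. It implies that every cocycle of degree $k$ and norm at most $\varepsilon$ is a coboundary. The next lemma shows how one more factor gains one more degree.

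\begin{lem}\label{L-key}
Assume that $C_{m-1}(W)$ has the filling property in degree $k-1$, and that the action of $F_m$ has spectral gap. For every $\eta>0$ there are $\varepsilon>0$ and $K\geq1$ with the following property. If $w=(u,v)\in C_m^k(W)$ and $|w|\leq\varepsilon$, then some $b\in C_{m-1}^{k-1}(W)$ satisfies
$$|b|\leq K|w|\qquad\text{and}\qquad|u-\delta b|\leq\eta|w|+K|\delta w|.$$
\end{lem}

\begin{proof}
Let $\varepsilon_0,K_0$ be the constants of the filling property in degree $k-1$. The constant $D$ and the neighbourhoods $\Omega_r$ refer to $j=m-1$. Put $\theta_0=1/(D+4)$.

The constants implied by $O(\cdot)$ will depend only on $K_0$ and on the sets $S_i$. In particular, they do not depend on $\eta$. For cochains, $p=q+O(\alpha)$ means $|p-q|=O(\alpha)$. It suffices to treat small $\eta\leq\theta_0$, and to obtain the conclusion with $O(\eta)$ in place of $\eta$.

Let $R=\lceil\eta^{-2}\rceil$, and let $N$ be the size of the ball of radius $R$ in $F_1\times\cdots\times F_{m-1}$. Thus $\mu(\Omega_R)\leq N\mu(\Omega)$ for every $\Omega$. Set
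$$\theta=\frac{\eta}{\sqrt N},\qquad\lambda=\frac{\eta^2\theta}{\sqrt N}.$$
Choose a measure $\nu$ on $F_m$ that witnesses spectral gap for $\lambda$. Let $\ell\geq1$ bound the word lengths in its support, and put
$$\varepsilon=\min\Big(\frac{\varepsilon_0}{\ell},\ \frac{\eta\theta}{\sqrt N}\Big).$$
Write $t=|w|$ and suppose that $0<t\leq\varepsilon$. If $|\delta w|>\eta t/\ell$, then $b=0$ works, provided that $K\geq\ell/\eta$. So assume that $|\delta w|\leq\eta t/\ell$. Below, $h$ ranges over the support of $\nu$.

\smallskip
\emph{Step 1: a bound independent of $h$.}
For $s\in S_m$ we have $|su-u-\delta v_s|\leq\eta t/\ell$ and $|v_s|\leq t$. Telescoping along a word for $h$ gives
$$hu-u=\delta v_h+\rho_h,\qquad|v_h|\leq\ell t\leq\varepsilon_0,\qquad|\rho_h|\leq\eta t.$$
In particular $|\delta v_h|\leq3t$. By the filling property we may subtract a coboundary from $v_h$ so that $|v_h|\leq3K_0t$.

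Now choose representatives of $u$, $v_h$ and $\rho_h$ with coordinates in $M$, at the cost of a factor two in the bounds on their norms. Keeping the same letters, we obtain in $C_{m-1}^k(M)$
\begin{equation}\label{E-main}
hu-u=\delta v_h+a_h+O(\eta t),\qquad |u|,\ |v_h|,\ |a_h|=O(t).
\end{equation}
Here $a_h$ is a constant cochain, and its bound follows from the others and \eqref{E-D}.

\smallskip
\emph{Step 2: removing the large values of $u$.}
Let $B=\{x:\|u\|(x)>\theta\}$. By Chebyshev's inequality,
$$\mu(B_R)^{1/2}=O(\sqrt N\,t/\theta)=O(\eta).$$
The function $f=\|u\|^2$ is bounded by the number of coordinates of $u$. Hence $\int f\,d\mu=O(t^2)$ and $\|f\|_2=O(t)$. Spectral gap gives
\begin{align*}
\sum_h\nu(h)\,|1_{B_R}hu|^2&=\int_{B_R}\nu*f\,d\mu\\
&\leq\mu(B_R)\int f\,d\mu+\lambda\|f\|_2\,\mu(B_R)^{1/2}\\
&=O(\eta^2t^2)+O(\lambda\sqrt N\,t^2/\theta)=O(\eta^2t^2).
\end{align*}
So there is $h_0$ with $|1_{B_R}h_0u|=O(\eta t)$. Also $|1_{B_R}a_{h_0}|=\mu(B_R)^{1/2}|a_{h_0}|=O(\eta t)$.

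Apply Lemma \ref{L-cut} to $v_{h_0}$ and $B$. For the resulting $r$, put $b_1=-1_{B_r}v_{h_0}$. By \eqref{E-main},
$$\delta b_1=1_{B_r}(u-h_0u+a_{h_0})+O(\eta t)=1_{B_r}u+O(\eta t).$$
Therefore $u'=1_{X\setminus B_r}u$ satisfies
\begin{equation}\label{E-uprime}
u-\delta b_1=u'+O(\eta t),\qquad\|u'\|_\infty\leq\theta,\qquad|u'|,\ |b_1|=O(t).
\end{equation}

\smallskip
\emph{Step 3: removing the large values of the primitives.}
Put $v_h'=v_h-hb_1+b_1$. By \eqref{E-main} and \eqref{E-uprime},
$$hu'-u'=\delta v_h'+a_h+O(\eta t),\qquad|v_h'|=O(t).$$
Fix $h$, and let $\Omega=\{x:\|v_h'\|(x)>\theta_0\}$. Then $\mu(\Omega_R)=O(Nt^2)$. Since $t\leq\theta$, we have $\|hu'-u'-a_h\|_\infty=O(\theta)$, and thus
$$|1_{\Omega_R}(hu'-u'-a_h)|=O(\theta\sqrt N\,t)=O(\eta t).$$
Apply Lemma \ref{L-cut} to $v_h'$ and $\Omega$. For the resulting radius $r'$, put $z_h=1_{X\setminus\Omega_{r'}}v_h'$. We get
\begin{equation}\label{E-z}
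\delta z_h=hu'-u'-a_h+O(\eta t),\qquad\|z_h\|_\infty\leq\theta_0,\qquad|z_h|=O(t).
\end{equation}

\smallskip
\emph{Step 4: averaging in the Lie algebra.}
For small $\eta$, the cochains $u'$, $a_h$ and $z_h$ are all bounded pointwise by $\theta_0$. Let $\tilde u$, $\tilde a_h$ and $\tilde z_h$ be their coordinatewise lifts to $E$, and define
$$e_h=\delta\tilde z_h-h\tilde u+\tilde u+\tilde a_h.$$
By \eqref{E-D}, $\|e_h\|_\infty\leq(D+3)\theta_0<1$. Hence $|e_h|=|\exp e_h|$, which is $O(\eta t)$ by \eqref{E-z}. Put $\tilde z=\sum_h\nu(h)\tilde z_h$. Averaging over $h$ gives
$$\tilde u+\delta\tilde z=\nu*\tilde u-\sum_h\nu(h)\tilde a_h+O(\eta t).$$
By spectral gap, $\nu*\tilde u$ lies within $\lambda|\tilde u|=O(\eta t)$ of a constant. So $b_2=-\exp\tilde z$ has norm $O(t)$, and $u'-\delta b_2$ lies within $O(\eta t)$ of a constant. By \eqref{E-uprime}, the image $b$ of $b_1+b_2$ in $C_{m-1}^{k-1}(W)$ satisfies $|b|=O(t)$ and $|u-\delta b|=O(\eta t)$.
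\end{proof}

\begin{prop}\label{P-filling}
If the action of each $F_i$ has spectral gap, then $C_m(W)$ has the filling property in every degree $k<m$.
\end{prop}

\begin{proof}
We induct on $m$, the case $m=0$ being trivial. Let $0\leq k<m$. The complex $C_{m-1}(W)$ has the filling property in degree $k-1$, say with constants $\varepsilon_0,K_0$. Put $K_1=1+2K_0|S_m|$, and let $\varepsilon,K$ be given by Lemma \ref{L-key} for $\eta=1/(2K_1)$. Decrease $\varepsilon$ so that $(1+2K)\varepsilon\leq\varepsilon_0$.

Let $w=(u,v)\in C_m^k(W)$ with $|w|\leq\varepsilon$, and let $b$ be as in the lemma. Write
$$(u',v')=w-\delta(b,0),\qquad u'=u-\delta b,\qquad v_s'=v_s-sb+b.$$
Then $|v_s'|\leq(1+2K)|w|\leq\varepsilon_0$. Since $\delta(u',v')=\delta w$, we also have $|\delta v_s'|\leq2|u'|+|\delta w|$. The filling property provides $a_s\in C_{m-1}^{k-2}(W)$ with
$$|a_s|\leq K_0|v_s'|,\qquad|v_s'-\delta a_s|\leq K_0(2|u'|+|\delta w|).$$
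For $\beta=(b,(-a_s)_s)$ we have $w-\delta\beta=(u',(v_s'-\delta a_s)_s)$, whose norm is at most $K_1(|u'|+|\delta w|)$. Thus there is a constant $K_2\geq1$, independent of $w$, such that
\begin{equation}\label{E-contract}
|\beta|\leq K_2|w|,\qquad|w-\delta\beta|\leq\tfrac12|w|+K_2|\delta w|.
\end{equation}

Now iterate, starting from $w_0=w$. As long as $|w_j|>4K_2|\delta w|$, apply \eqref{E-contract} to $w_j$ and set $w_{j+1}=w_j-\delta\beta_j$. Then $\delta w_{j+1}=\delta w$ and $|w_{j+1}|\leq\frac34|w_j|$. Hence $\sum_j|\beta_j|\leq4K_2|w|$, and the sum $\sum_j\beta_j$ exists by completeness. Whether or not the process stops, we obtain $|w-\delta\sum_j\beta_j|\leq4K_2|\delta w|$.
\end{proof}

\section{More than $k$ factors are sufficient}

Fix a countable group $\Gamma$ and a Bernoulli shift $X$ of $\Gamma$. A group equipped with a homomorphism to $\Gamma$ acts on $W(X)$ through that homomorphism.

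\begin{lem}\label{L-free}
Let $F=F_1\times\cdots\times F_m$ be a product of finitely generated free groups. Let $F\to\Gamma$ be a homomorphism under which each $F_i$ has nonamenable image. Then $H^k(F,W(X))=0$ for all $k<m$.
\end{lem}

\begin{proof}
Let $Y=\R^\Gamma$ with the product of standard Gaussian measures. Every Bernoulli shift of $\Gamma$ with nonatomic base is isomorphic to $Y$. This applies to $Y^p$ and to $X\times Y^p$ for all $p\geq1$.

We first prove the lemma for $Y$, by induction on $k$. Let $0\leq k<m$, and assume that $H^q(F,W(Y))=0$ for $q<k$. Applying Lemma \ref{L-algebra}(2) to the second sequence in Lemma \ref{L-Fubini}, we see that
$$d_*:H^k(F,W(Y))\to H^k(F,W(Y^2))$$
is injective. We show that it is also zero.

The maps $\phi_t(y_0,y_1)=(\cos t)y_0+(\sin t)y_1$ from $Y^2$ to $Y$ are equivariant and measure preserving. For $f\in M(Y)$, the path $t\mapsto f\circ\phi_t$ is continuous in measure. Indeed, by Lusin's theorem $f$ is uniformly continuous on compact sets of measure close to one, and $\phi_t$ depends continuously on $t$ at each point.

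So for a cocycle $c\in C_m^k(W(Y))$, the cocycles $c_t=c\circ\phi_t$ form a continuous path in $C_m^k(W(Y^2))$. By Example \ref{Ex-gap} and Proposition \ref{P-filling}, all sufficiently small cocycles in this group are coboundaries. Hence the class of $c_t$ is locally constant in $t$, and $dc=c_{\pi/2}-c_0$ is a coboundary. This proves that $H^k(F,W(Y))=0$.

Finally, apply Lemma \ref{L-algebra}(2) to the first sequence in Lemma \ref{L-Fubini}. For $k<m$, it embeds $H^k(F,W(X))$ in $H^k(F,W(X\times Y))=0$.
\end{proof}

Since the homomorphism in Lemma \ref{L-free} need not be injective, we can pass to arbitrary factors.

\begin{prop}\label{P-product}
Let $G=G_1\times\cdots\times G_m$ be a countable group. Let $G\to\Gamma$ be a homomorphism under which each $G_i$ has nonamenable image. Then $H^k(G,W(X))=0$ for all $k<m$.
\end{prop}

\begin{proof}
We induct on $m$; there is nothing to prove for $m=0$. Fix $i$, and let $G'$ be the product of the factors other than $G_i$. By the induction hypothesis and Lemma \ref{L-algebra}(1), $H^k(G,W(X))=0$ for $k<m-1$, and the restriction
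$$H^{m-1}(G,W(X))\to H^{m-1}(G',W(X))$$
is injective.

A nonamenable group has a finitely generated nonamenable subgroup. So there are a finitely generated free group $F_i$ and a homomorphism $F_i\to G_i$ whose image in $\Gamma$ is nonamenable. The restriction above factors through $H^{m-1}(G'\times F_i,W(X))$. Therefore $H^{m-1}(G,W(X))$ embeds in the latter group.

The group $G'\times F_i$ satisfies the same hypotheses as $G$. Replacing the factors one after another, we embed $H^{m-1}(G,W(X))$ in $H^{m-1}(F_1\times\cdots\times F_m,W(X))$, which is zero by Lemma \ref{L-free}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-product}]
Apply Proposition \ref{P-product} to the normal subgroup. Lemma \ref{L-algebra}(1) then gives $H^k(\Gamma,W(X))=0$ for all $k<m$, and \eqref{E-reduction} completes the proof.
\end{proof}

\begin{example}\label{Ex-all}
\begin{enumerate}
\item A Bernoulli relation of $\F_2\times\F_2\times\F_2$ has $H^2(\cR,\T)\cong\T^{12}$, since the second homology of this group is $\Z^{12}$.
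\item An infinite direct sum of nonamenable groups is a product of $m$ nonamenable groups for every $m$. If $\Gamma$ has such a normal subgroup, then $\iota_k$ is an isomorphism in all degrees. This covers every wreath product $L\wr H$ of countable groups with $L$ nonamenable and $H$ infinite.
\end{enumerate}
\end{example}

\subsection{Arithmetic groups}
We now use a general position argument of the kind familiar from homological stability. Let $V$ be a finite-dimensional $\Q$-vector space. A subgroup $\Delta\leq\SL(V)$ is \emph{arithmetic} if it is commensurable with $\SL(L)$ for a lattice $L\subset V$. This does not depend on $L$, and such a group is nonamenable when $\dim V\geq2$.

Given a decomposition $V=U\oplus U'$, we let $\SL(U)$ act trivially on $U'$. Then $\Delta\cap\SL(U)$ is arithmetic in $\SL(U)$, as one sees by choosing $L$ compatible with the decomposition. Put $\kappa(n)=\lfloor(n+1)/3\rfloor$.

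\begin{prop}\label{P-arith}
Let $\Delta\leq\SL(V)$ be arithmetic, where $\dim V=n$. Let $P$ be a product of $r\geq0$ nonamenable groups, and suppose that $\Delta\times P$ is embedded in $\Gamma$. Then
$$H^k(\Delta\times P,W(X))=0\qquad\text{for all }k<r+\kappa(n).$$
\end{prop}

\begin{proof}
Write $W=W(X)$. We induct on $n$, for all $r$ at once. The cases $n\leq4$ follow from Proposition \ref{P-product}. So let $n\geq5$ and $k<r+\kappa(n)$, which means that $k\leq r+\kappa(n-3)$.

\smallskip
\emph{Claim.} Let $\Delta'\leq\SL(V')$ be arithmetic, where $n'=\dim V'$ equals $n$ or $n-1$, and let $\Delta'\times P$ be embedded in $\Gamma$. A class in $H^k(\Delta'\times P,W)$ is zero if it restricts to zero on $\Delta'_{(v,f)}\times P$ for every pair $(v,f)\in V'\times V'^*$ with $f(v)\neq0$. Here $\Delta'_{(v,f)}$ denotes the stabilizer of the pair.

\smallskip
For $0\leq p\leq n'-1$, let $L_p$ be the free abelian group on the tuples
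$$\sigma=((v_0,f_0),\dots,(v_p,f_p))\in(V'\times V'^*)^{p+1}$$
for which all principal minors of the matrix $(f_i(v_j))$ are nonzero. For such a tuple, $V'$ is the direct sum of the span of the $v_j$ and the space $V_\sigma=\bigcap_i\ker f_i$, which has dimension $n'-p-1$. The stabilizer $\Delta'_\sigma$ is the arithmetic group $\Delta'\cap\SL(V_\sigma)$. With the simplicial boundary we obtain a complex of $\Delta'$-modules
$$L_{n'-1}\to\cdots\to L_0\to\Z\to0.$$

This complex is exact at $\Z$ and at $L_p$ for $p\leq n'-2$. To see this, fix a tuple $\sigma$ of degree $p\leq n'-2$. The condition that $((v,f),\sigma)$ is again an admissible tuple is Zariski open in $(v,f)$. It is satisfied when $v\in V_\sigma$, $f(v)=1$ and $f$ vanishes on all $v_j$. Since $\Q$ is infinite, one pair $(v,f)$ works for any finite family of such tuples. Every cycle of degree $p$ therefore bounds its cone.

Continue the complex to a resolution of $\Z$ by choosing free $\Z\Delta'$-modules $L_p$ for $p\geq n'$, and let $P$ act trivially on all $L_p$. The terms are free abelian groups, so
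$$0\to W\to\Hom(L_0,W)\to\Hom(L_1,W)\to\cdots$$
is an exact sequence of $(\Delta'\times P)$-modules. By Shapiro's lemma, the group $H^{k-p}(\Delta'\times P,\Hom(L_p,W))$ is a product of groups $H^{k-p}(\Delta'_\sigma\times P,W)$ if $p<n'$. It is a product of copies of $H^{k-p}(P,W)$ if $p\geq n'$.

For $1\leq p<n'$ we have $n'-p-1\geq(n-3)-(p-1)$, and so
$$k-p\leq r+\kappa(n-3)-p<r+\kappa(n'-p-1).$$
The corresponding groups vanish by the induction hypothesis. For $p\geq n'$ we have $k-p<r$, and they vanish by Proposition \ref{P-product}. Lemma \ref{L-algebra}(2) now proves the claim, because the map in degree $p=0$ is the product of the restrictions.

\smallskip
Apply the claim to $\Delta$, and then to each stabilizer $\Delta_{(v,f)}$, which is arithmetic in $\SL(\ker f)$. It remains to show that every class in $H^k(\Delta\times P,W)$ restricts to zero on $(\Delta\cap\SL(U'))\times P$, whenever $V=U\oplus U'$ and $\dim U=2$. This restriction factors through
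$$H^k\big((\Delta\cap\SL(U'))\times(\Delta\cap\SL(U))\times P,\ W\big).$$
The group $(\Delta\cap\SL(U))\times P$ is a product of $r+1$ nonamenable groups, and $k<r+1+\kappa(n-2)$. So the displayed group is zero by the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-SL}]
The inequality $n\geq3k+2$ is equivalent to $k<\kappa(n)$. Apply Proposition \ref{P-arith} with $\Delta=\Gamma$ and $r=0$, and then \eqref{E-reduction}.
\end{proof}

\section{Exactly $k$ factors are not sufficient}

The obstruction in the top degree is a count of cells in finite quotients.

\begin{proof}[Proof of Theorem \ref{T-sharp}]
Let $\Gamma=(\F_r)^m$ and $A=\Z/2\Z$. In the complex of Section \ref{S-complex} we have
$$C_m^m(V)=V^I,\qquad C_m^{m-1}(V)=V^J,\qquad|I|=r^m,\qquad|J|=mr^{m-1}.$$
Thus $|J|<|I|$. Let $X=(A^I)^\Gamma$ with the uniform product measure and the action $(gx)_h=x_{g^{-1}h}$. The function $c(x)=x_e$ belongs to $C_m^m(M(X))$, and it is a cocycle because there are no cochains of higher degree. Suppose that its class lies in the image of $\iota_m$, so that $c=\delta b+a$ with $a$ constant.

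Fix $0<\varepsilon<1/4$. Approximating $b$, we find $b':X\to A^J$, depending on finitely many coordinates, such that $c=\delta b'+a$ outside a set of measure at most $\varepsilon$. This identity involves only the coordinates in some finite set $T\subset\Gamma$. As $\Gamma$ is infinite and residually finite, it has arbitrarily large finite quotients $Q$ into which $T$ injects.

Regard $x\in(A^I)^Q$ as a periodic point of $X$, and define $\beta_x\in(A^J)^Q$ by $\beta_x(q)=b'(q^{-1}x)$. The configuration
$$x'=\big((\delta b')(q^{-1}x)+a\big)_{q\in Q}$$
is determined by $\beta_x$, so it takes at most $2^{|J||Q|}$ values. For uniformly random $x$ and any fixed $q$, the probability that $x_q\neq x'_q$ is at most $\varepsilon$. By Markov's inequality, at least half of all $x$ differ from $x'$ in at most $2\varepsilon|Q|$ places. H\mbox{ence}
$$\tfrac12\,2^{|I||Q|}\leq2^{|J||Q|}\cdot2^{\mathrm h(2\varepsilon)|Q|}\cdot2^{2\varepsilon|I||Q|},$$
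where $\mathrm h$ is the binary entropy function. Letting $|Q|\to\infty$ and then $\varepsilon\to0$ gives $|I|\leq|J|$, a contradiction.
\end{proof}

\section{Equivalence relations and Cartan inclusions}

Bernoulli shifts of infinite groups are essentially free and ergodic, so the preceding theorems compute the cohomology of their orbit relations. Since $\T$ is divisible, we have
\begin{equation}\label{E-UCT}
H^k(\Gamma,\T)\cong\Hom(H_k(\Gamma,\Z),\T).
\end{equation}

We use the classification of Feldman and Moore \cite{FM}. Every Cartan inclusion in a separable $\mathrm{II}_1$ factor has the form $L^\infty(X)\subset L(\cR,\sigma)$, where $\sigma$ is a $\T$-valued $2$-cocycle. Two such inclusions are isomorphic if and only if some isomorphism between the equivalence relations matches the cohomology classes of the cocycles.

\begin{proof}[Proof of Corollary \ref{C-main}]
(1) For $n\geq5$ we have $H_2(\SL_n(\Z),\Z)\cong\Z/2\Z$ by \cite[Sections 5 and 10]{Milnor}. Theorem \ref{T-SL} and \eqref{E-UCT} give $H^2(\cR,\T)\cong\Z/2\Z$ for $n\geq8$. Automorphisms of $\cR$ act on this group by group automorphisms, hence trivially. So the two classes give two nonisomorphic Cartan inclusions, and there are no others.

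(2) The Pontryagin duals $\widehat K_k$ are countable. Take a connected CW complex with homology $\widehat K_k$ in each degree $k\geq1$, such as a wedge of Moore spaces. By the Kan--Thurston theorem \cite{KT}, there is a group $G$ with the same integral homology.

We may assume that $G$ is countable. Indeed, homology commutes with directed unions. Start with a countable subgroup whose homology maps onto that of $G$, and repeatedly enlarge it to a countable subgroup in which the kernel of this map dies. The union of these subgroups has the same homology as $G$.

Let $H$ be Higman's four-generator group, which is acyclic \cite{BDH} and contains nonabelian free subgroups. Put $\Gamma=G\times\bigoplus_{\mathbb N}H$. The K\"unneth formula and passage to directed unions give $H_k(\Gamma,\Z)\cong\widehat K_k$ for $k\geq1$. By Example \ref{Ex-all}(2) and \eqref{E-UCT}, the orbit relation $\cR$ of any Bernoulli shift of $\Gamma$ satisfies $H^k(\cR,\T)\cong K_k$ for all $k\geq1$.
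\end{proof}

\end{document}
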